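\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ara}{ara}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}

\title{Descent for the number of defining equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $I$ be an ideal in a Noetherian ring. We prove that if $I$ is generated up to radical by $c$ elements in some integral extension, then $I$ itself is generated up to radical by $2c$ elements. The bound depends neither on the degree of the extension nor on the dimension of the ring. We deduce a similar descent along flat maps of finite type and along completion. For instance, a complex affine algebraic set that is locally the zero set of $c$ holomorphic functions is the zero set of $2c+1$ polynomials. The same method shows that an algebraic set of codimension $c$, which is a local complete intersection outside a set of dimension $s$, is defined by $3c-2+s$ equations.
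\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a Noetherian ring and $I\subseteq R$ an ideal. The local cohomology modules $H^i_I(R)$ can be computed from the \v{C}ech complex of any set of elements generating $I$ up to radical. The least size of such a set is the \emph{arithmetic rank} $\ara(I)$. It therefore bounds the cohomological dimension:
\[
\cd(I):=\max\{i \mid H^i_I(R)\neq 0\}\ \le\ \ara(I).
\]
This inequality is a principal reason for computing the support of local cohomology. For polynomial rings in characteristic zero, that computation is the subject of the work of U.~Walther \cite{Wa} and of J.~\`Alvarez Montaner and A.~Leykin \cite{AL}. Both test their methods on the minors of a generic $2\times 3$ matrix, where $H^3_I(R)\neq0$ shows that two equations do not suffice.

Upper bounds for the arithmetic rank are much harder to obtain. D.~Eisenbud and E.~G.~Evans \cite{EE} showed that $n$ equations suffice in $\bA^n$, and G.~Lyubeznik \cite{Ly} lowered this number under additional hypotheses. Exact values are known for affine curves in positive characteristic \cite{CN} and for families with much structure, see for example \cite{BS}, \cite{BPW}. One source of difficulty is that the usual reductions are not available. To bound $\cd(I)$ one may localize, complete, extend the ground field, treat each irreducible component separately, or pass to a finite cover. Equations found after such a reduction cannot be brought back to $R$ in an evident way. If $S$ is a finite free $R$-algebra of rank $d$ and $u_1,\dots,u_c$ generate $IS$ up to radical, the coefficients of the norm of $\sum u_jT^{j-1}$ give
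\[
\ara(I)\le d(c-1)+1 .
\]
We know of no general bound in the literature that is independent of the cover.

Our aim is to show that each of these reductions costs essentially a factor of two at most. The main result, Theorem \ref{main}, is that
\[
\ara(IS)\ \le\ \ara(I)\ \le\ 2\ara(IS)
\]
for every integral extension $R\subseteq S$. No assumption is made on flatness, characteristic or singularities. In Theorem \ref{flat} and Corollary \ref{formal} we deduce that $\ara(I)\le 2c+2$ if $c$ equations suffice locally in the flat topology or, for algebras of finite type over a field, in every completed local ring. So the analytic types of the singularities of an affine algebraic set determine its number of equations up to roughly a factor of two.

The idea is to push forward the whole flag $V(u_1)\supseteq V(u_1,u_2)\supseteq\cdots$, rather than the equations $u_j$. The differences of consecutive images need not be affine, so we do not get an affine stratification in the sense of M.~Roth and R.~Vakil \cite{RV}. However, by Chevalley's theorem, a subset of such a difference is affine as soon as it is closed in the complement of $V(I)$. This allows us to remove the images one at a time, starting with the smallest, at the price of two equations each.

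The method also applies to the finite covers given by Noether normalization. A.~Ogus \cite{Og} and G.~Faltings \cite{Fa} proved vanishing theorems for local cohomology in small codimension. For instance, $\cd(I)\le 2c-1$ for the cone over a projective local complete intersection of codimension $c$. Theorem \ref{codim} is a counterpart for equations: $\ara(I)\le 3c-2+s$, where $s$ bounds the dimension of the locus where $I$ needs more than $c$ generators.

\section{Basics on the arithmetic rank}

Rings are commutative and $I$ is always a finitely generated ideal. We write
\[
X=\Spec R,\qquad V=V(I),\qquad U=X\setminus V,
\]
and $D(f)$ for the complement of $V(f)$. We say that elements $f_1,\dots,f_r$ \emph{avoid} a subset $T\subseteq X$ if they have no common zero on $T$. Generators up to radical may be replaced by their powers, so $\ara(I)\le r$ if and only if some $r$ elements of $I$ avoid $U$.

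For any $R$-algebra $S$ we have $\ara(IS)\le\ara(I)$. If $I=(g_1,\dots,g_m)$, then $\ara(IS)\le c$ holds exactly when, for some $N$, the system
\begin{equation}\label{system}
u_i=\sum_j\xi_{ij}g_j\quad(1\le i\le c),\qquad g_j^N=\sum_i\eta_{ji}u_i\quad(1\le j\le m)
\end{equation}
has a solution in $S$. A solution involves finitely many elements. Hence the inequality descends to a finitely generated subalgebra of $S$, and it spreads from a local ring $S_\fp$ to some $S_\lambda$ with $\lambda\notin\fp$.

A Noetherian scheme is affine if and only if its reduction is, so we may speak of affine closed subsets of $U$. We will use the following classical result.

\begin{theorem}[Chevalley, {\cite[II, 6.7.1]{EGA}}]\label{chev}
Let $T'\to T$ be a finite surjective morphism of separated Noetherian schemes. If $T'$ is affine, then so is $T$.
\end{theorem}

\subsection{Norms}
Over a normal base, a single equation descends at no cost.

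\begin{lemma}\label{norm}
Let $R\subseteq S$ be an integral extension of domains with $R$ normal, and let $\pi:\Spec S\to\Spec R$. For every $u\in S$ there is $\nu\in R$ with $\pi(V(u))=V(\nu)$.
\end{lemma}

\begin{proof}
The minimal polynomial $P$ of $u$ over the fraction field of $R$ has coefficients in $R$, so $R[u]=R[T]/(P)$. Thus $R[u]/(u)=R/(\nu)$ with $\nu=P(0)$. The claim follows because $\Spec S\to\Spec R[u]$ is surjective.
\end{proof}

\section{Algorithmic construction of equations}

We need two procedures. Each maintains a list of functions without common zero on $U$, all of which lie in $I$ except the last one, and moves the last one into $I$ step by step.

The first treats the case where $U$ is affine. One equation need not suffice in this case, see \cite[\S2]{RV} or Example \ref{cusp}.

\begin{algorithm}[Two equations for an affine set]\label{alg1}\

\noindent{\sc Input:} A Noetherian ring $R$ and an ideal $I=(u_1,\dots,u_m)$ such that $U$ is affine.

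\noindent{\sc Output:} Two elements of $I$ that avoid $U$.

\smallskip
Let $B=\Gamma(U,\mathcal O_X)$, and let $\bar R$ and $\bar I$ be the images of $R$ and $I$ in $B$. Put $J_j=(u_{j+1},\dots,u_m)B$. Start with $f=0$ and $g=1$. For $j=1,\dots,m$:
\begin{itemize}
\item[\textbf{(1)}] Write $g=a+u_jb+z$ with $a\in\bar I$, $b\in B$ and $z\in J_j$.
\item[\textbf{(2)}] Choose $N\ge1$ with $u_j^Ng\in\bar I$, and then $M\ge1$ with $b^Nf^M\in\bar I$. Put
\[
f'=u_j^Ng+f^M .
\]
\item[\textbf{(3)}] Choose $K\ge1$ and $h\in B$ such that $g'=g^K-hf'$ lies in $\bar I+J_j$.
\item[\textbf{(4)}] Replace $(f,g)$ by $(f',g')$.
\end{itemize}

\noindent{\sc Return:} Preimages in $I$ of $f$ and $g$.
\end{algorithm}

\begin{proof}[Proof of correctness]
Since $U$ is affine, $J_0=IB=B$. The cokernel of $R\to B$ is the $I$-torsion module $H^1_I(R)$. Therefore
\begin{equation}\label{poles}
\text{for every } \beta\in B \text{ we have } \bar I^L\beta\subseteq\bar I \text{ for all large } L.
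\end{equation}
We show by induction that after the $j$-th round
\[
f\in\bar I,\qquad g\in\bar I+J_j,\qquad fB+gB=B .
\]
This holds for $j=0$, and for $j=m$ it is what we want.

Assume it for $j-1$. Step (1) is possible by this assumption, and step (2) by \eqref{poles}. We have $f'\in\bar I$. Since $f'\equiv f^M$ modulo $g$, we also have $f'B+gB=B$. Hence $f'B+g'B=B$ for any $K$ and $h$, and it only remains to justify step (3).

In the ring $C=B/(f'B+J_j)$ we have $g-a=u_jb$, so
\[
g(g-a)^N=b^Nu_j^Ng=-b^Nf^M .
\]
Both $a$ and $b^Nf^M$ belong to $\bar I$. Expanding, we get $g^{N+1}\in\sum_{i=0}^N\bar Ig^i$ in $C$. Thus $E=\sum_{i=0}^N\bar Rg^i$ is a subring of $C$ and $g^{N+1}\in\bar IE$. It follows that
\[
g^{(N+1)L}\in\bar I^LE=\sum_{i=0}^N\bar I^Lg^i\qquad\text{for all }L\ge1 .
\]
By \eqref{poles}, applied to $1,g,\dots,g^N$, the right side lies in the image of $\bar I$ for large $L$. We take $K=(N+1)L$.
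\end{proof}

\begin{corollary}\label{two}
If $R$ is Noetherian, every affine closed subset $T$ of $U$ is avoided by two elements of $I$.
\end{corollary}

\begin{proof}
Write $T=U\cap V(J)$, apply Algorithm \ref{alg1} to the image of $I$ in $R/J$, and lift the output to $I$.
\end{proof}

The second procedure patches local equations. It uses a determinant from which a pure power has been subtracted. M.~Barile and N.~Terai \cite{BT} used this device for Stanley--Reisner ideals.

Here $R$ need not be Noetherian. Fix $r\ge1$, and call $\lambda\in R$ \emph{admissible} if $\ara(IR_\lambda)\le r$. Multiples of admissible elements are admissible. So the sums of admissible elements form an ideal, which we denote by $\Lambda_r$. A prime $\fp$ contains $\Lambda_r$ if and only if $\ara(IR_\fp)>r$.

\begin{algorithm}[Patching]\label{alg2}\

\noindent{\sc Input:} Elements $f_1,\dots,f_r\in I$ and $\theta\in I+\Lambda_r$ that together avoid $U$.

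\noindent{\sc Output:} $r+1$ elements of $I$ that avoid $U$.

\smallskip
Write $\theta\equiv\lambda_1+\dots+\lambda_m$ modulo $I$, with all $\lambda_i$ admissible. While $m>0$, put $\lambda=\lambda_1$ and do the following.
\begin{itemize}
\item[\textbf{(1)}] Choose $y_1,\dots,y_r\in I$ that avoid $U\cap D(\lambda)$.
\item[\textbf{(2)}] Choose $N\ge 1$ and a matrix $A=(a_{ij})$ with entries in $I$ such that $\lambda^Nf_i^N=\sum_ja_{ij}y_j$ for all $i$.
\item[\textbf{(3)}] Put
\[
f_i'=\theta y_i+f_i^N,\qquad \Delta=\det(\theta\lambda^N\,\mathrm{Id}+A),\qquad \theta'=\theta^{\,r+Nr+1}-\lambda\Delta .
\]
\item[\textbf{(4)}] Replace $(f,\theta)$ by $(f',\theta')$, and write $\theta'$ modulo $I$ as a sum of $m-1$ admissible elements.
\end{itemize}

\noindent{\sc Return:} $f_1,\dots,f_r,\theta$.
\end{algorithm}

\begin{proof}[Proof of correctness]
The element $\lambda f_i$ vanishes on $V(y_1,\dots,y_r)$ and lies in $I$. So its large powers lie in $I\cdot(y_1,\dots,y_r)$, and step (2) is possible. Clearly $f_i'\in I$.

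Let $x\in U$ be a common zero of the $f_i'$. If $\theta(x)=0$, then all $f_i(x)=0$, which is excluded. So $\theta(x)\neq0$. We have the identity of column vectors
\[
\lambda^Nf'=(\theta\lambda^N\,\mathrm{Id}+A)\,y .
\]
If $\lambda(x)\ne0$, then $y(x)\neq0$, and this identity gives $\Delta(x)=0$. In either case $\lambda\Delta$ vanishes at $x$, so $\theta'(x)\neq0$. Thus $f',\theta'$ avoid $U$.

Modulo $I+(\lambda_2,\dots,\lambda_m)$ we have $\theta\equiv\lambda$ and $\lambda\Delta\equiv\theta^r\lambda^{Nr+1}$. Hence $\theta'$ belongs to this ideal, and step (4) is possible. When $m=0$ we have $\theta\in I$.
\end{proof}

\section{Arithmetic rank and finite covers}

From now on $R$ is Noetherian. Let $\pi:Y=\Spec S\to X$ be a finite morphism, and let $u_1,\dots,u_c\in S$ avoid $\pi^{-1}(U)$. Put
\[
W_j=U\cap\pi\bigl(V(u_1,\dots,u_j)\bigr)\qquad(0\le j\le c).
\]
These are closed subsets of $U$, and $W_0\supseteq W_1\supseteq\dots\supseteq W_c=\emptyset$. We first look at small $c$, assuming that $\pi$ is surjective and that $u_j\in IS$.

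\subsection{The cases $c=1$ and $c=2$}
If $c=1$, then $\pi^{-1}(U)=D(u_1)$ is affine. So $U$ is affine by Theorem \ref{chev}, and two equations suffice.

If $c=2$, then $W_1$ is the image of the affine scheme $V(u_1)\cap D(u_2)$. So it is affine, and it is avoided by some $f,g\in I$. The open set $U\setminus W_1$ may fail to be affine. Its preimage is obtained from $D(u_1)$ by removing the points that $\pi$ identifies with points of $V(u_1)$, and these may form a set of codimension two or more. But the only set left to deal with is $T=U\cap V(f,g)$. Its preimage is closed in $\pi^{-1}(U)$ and contained in $D(u_1)$, so it is affine. Hence $T$ is affine, and two more equations finish the job.

\subsection{The general case}
We allow an auxiliary closed set $Z$, which will be needed in Section 5. For the main theorem we will take $Z=V$.

\begin{proposition}\label{flag}
Let $Z\subseteq V$ be a closed set such that the inclusion $U\to X\setminus Z$ is an affine morphism. Let $0\le e\le c$, and assume that
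\begin{equation}\label{cond}
V(u_1,\dots,u_e)\cap\pi^{-1}(Z)\subseteq V(u_1,\dots,u_c).
\end{equation}
Then $W_e$ is avoided by $2(c-e)$ elements of $I$.
\end{proposition}

\begin{proof}
We show by descending induction that $W_j$ is avoided by $2(c-j)$ elements of $I$, for $e\le j\le c$. This is clear for $j=c$.

Let $e\le j<c$, and let $F$ be a list of $2(c-j-1)$ elements of $I$ that avoids $W_{j+1}$. The set $T=W_j\cap V(F)$ is closed in $U$ and disjoint from $W_{j+1}$. By Corollary \ref{two}, it is enough to prove that $T$ is affine.

Give $T$ and
\[
T'=\pi^{-1}(T)\cap V(u_1,\dots,u_j)
\]
their reduced structures. The morphism $T'\to T$ is finite, and it is surjective because $T\subseteq W_j$. Since $T\cap W_{j+1}=\emptyset$, the function $u_{j+1}$ has no zero on $T'$. So $T'$ is the preimage of $T$ in the affine scheme
\[
Y_j=V(u_1,\dots,u_j)\cap D(u_{j+1}).
\]
By \eqref{cond}, $\pi$ maps $Y_j$ into $X\setminus Z$. The morphism $T\to X\setminus Z$ is affine, being a closed immersion followed by an affine morphism. Therefore $Y_j\times_{X\setminus Z}T$ is affine, and so is its reduction $T'$. By Theorem \ref{chev}, $T$ is affine.
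\end{proof}

\begin{theorem}\label{main}
Let $R$ be a Noetherian ring, and let $R\to S$ be an integral homomorphism such that $\Spec S\to\Spec R$ is surjective. Then, for every ideal $I\subseteq R$,
\[
\ara(IS)\ \le\ \ara(I)\ \le\ 2\ara(IS).
\]
If $R$ is a normal domain and $I\ne0$, then $\ara(I)\le 2\ara(IS)-1$.
\end{theorem}

\begin{proof}
Only the upper bounds need proof. Let $c=\ara(IS)$. Replace $S$ by the subalgebra generated by a solution of \eqref{system}. Then $\pi:\Spec S\to X$ is finite and surjective, and we have $u_1,\dots,u_c\in IS$ that avoid $\pi^{-1}(U)$.

Take $Z=V$. Condition \eqref{cond} holds for every $e$, because all the $u_j$ vanish on $\pi^{-1}(V)$. Since $W_0=U$, Proposition \ref{flag} with $e=0$ gives $\ara(I)\le2c$.

Now let $R$ be a normal domain and $I\neq0$, so that $c\ge1$. We may divide $S$ by a prime lying over $(0)$. By Lemma \ref{norm}, $\pi(V(u_1))=V(\nu)$ for some $\nu\in R$. This set contains $V$, so after taking a power we have $\nu\in I$. The zero set of $\nu$ on $U$ is $W_1$, which is avoided by $2(c-1)$ elements of $I$.
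\end{proof}

\begin{remark}
Surjectivity alone gives no bound. If $R$ is a domain and $g_1,\dots,g_m$ are nonzero generators of $I$, take the product $S=\prod_iR[I/g_i]$ of the charts of the blow-up. Then $\Spec S\to X$ is surjective and $IS$ is principal.
\end{remark}

\subsection{Flat base change}

\begin{theorem}\label{flat}
Let $R$ be a Noetherian ring, $I$ an ideal and $c\ge1$. Assume that for every maximal ideal $\fm\supseteq I$ there are a flat $R$-algebra $S$ of finite type and a prime $\mathfrak n\subset S$ over $\fm$ with $\ara(IS_{\mathfrak n})\le c$. Then $\ara(I)\le2c+2$. If $R$ is a normal domain, then $\ara(I)\le2c+1$.
\end{theorem}

\begin{proof}
After inverting one element in each $S$ we may assume that $\ara(IS)\le c$. The images of the schemes $\Spec S$ are open in $X$. Together with the sets $D(f)$, $f\in I$, they cover $X$. Take a finite subcover and form the product of the corresponding algebras. We get a single faithfully flat algebra $S$ of finite type with $\ara(IS)\le c$. By \cite[IV, 17.16.2]{EGA}, such an algebra maps to one that is faithfully flat, of finite type and quasi-finite over $R$. So we may assume that $S$ is quasi-finite.

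Let $\fp$ be a minimal prime of $R$, and let $A$ be the integral closure of $R/\fp$ in an algebraic closure $K$ of its fraction field. We claim that $\ara(IA)\le c+1$.

Let $P$ be a prime of $A$. Since $S\otimes_RA$ is faithfully flat over $A$, it has primes $Q_0\subseteq Q$ lying over $(0)\subseteq P$. The domain $B=(S\otimes_RA)/Q_0$ is of finite type and quasi-finite over $A$. Its fraction field is finite over $K$, hence equal to $K$. In particular, $A$ is integrally closed in $B$. In this situation Zariski's Main Theorem \cite[Tag 00Q9]{St} gives $\lambda\in A\setminus P$ with $A_\lambda=B_\lambda$. Thus there is a homomorphism of $R$-algebras $S\to A_\lambda$, and $\ara(IA_\lambda)\le c$.

As $P$ was arbitrary, the ideal $\Lambda_c$ attached to $IA$ is the unit ideal. Algorithm \ref{alg2} with input $f_1=\dots=f_c=0$ and $\theta=1$ proves the claim.

The product of the rings $A$, over the finitely many minimal primes of $R$, is integral over $R$, and its spectrum maps onto $X$. We conclude by Theorem \ref{main}.
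\end{proof}

\begin{corollary}\label{formal}
Let $R$ be an algebra of finite type over a field, and let $c\geq 1$. Assume that $\ara(I\widehat{R_\fm})\le c$ for every maximal ideal $\fm\supseteq I$. Then $\ara(I)\le2c+2$, and $\ara(I)\le 2c+1$ if $R$ is a normal domain.

In particular, an algebraic set in $\bC^n$ that is locally the zero set of $c$ holomorphic functions is the zero set of $2c+1$ polynomials.
\end{corollary}

\begin{proof}
By Artin approximation \cite[Thm. 1.10]{Ar}, a finite system of polynomial equations over $R$ with a solution in $\widehat{R_\fm}$ has a solution in an \'etale neighborhood of $\fm$. We apply this to \eqref{system} and use Theorem \ref{flat}. For the last statement, the analytic Nullstellensatz gives a solution of \eqref{system} in convergent power series at each point.
\end{proof}

\section{Examples and applications}

\subsection{Components and ground fields}

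\begin{example}
Let $\fp_1,\dots,\fp_d$ be the minimal primes of $R$. Theorem \ref{main} for $S=\prod R/\fp_i$ gives
\[
\ara(I)\le 2\max_i\ \ara\bigl(I(R/\fp_i)\bigr),
\]
whatever the number of components and the way they meet. Each $R/\fp_i$ may be replaced by its normalization.
\end{example}

\begin{example}
Let $I\subset\bQ[x_1,\dots,x_n]$ be a nonzero ideal whose zero set is defined by $c$ polynomials over $\bC$. By the Nullstellensatz, \eqref{system} then has a solution with coefficients in a number field. So $2c-1$ polynomials with rational coefficients suffice, whatever the degree of that field.
\end{example}

\begin{example}\label{cusp}
The bound $2c$ is attained for $c=1$. Let $k$ have characteristic zero, let $R=k[t^2,t^3]\subset S=k[t]$, and let $I=(t^2-1,t^3-1)$. Then $IS=(t-1)$. A single generator of $I$ up to radical would be a scalar multiple of some $(t-1)^N$. This polynomial has a nonzero linear term, so it is not in $R$. Hence $\ara(I)=2$.
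\end{example}

\subsection{Algebraic sets of small codimension}
Let $k$ be an infinite field and $c\ge1$. For an ideal $I$ in a Noetherian $k$-algebra $R$, consider the following condition.

\smallskip
$(*)$ There are a finite morphism $\pi:\Spec S\to X$ and elements $u_1,\dots,u_c\in S$ with $\pi(V(u_1,\dots,u_c))=V$. Moreover, for every $k$-linear combination $\ell$ of the $u_j$, the set $\pi(V(\ell))$ is the zero set of one element of $R$.
\smallskip

Images commute with base change. So $(*)$ passes from $I$ to its extension in any Noetherian $R$-algebra.

\begin{lemma}\label{noether}
Condition $(*)$ holds for every proper ideal of $k[x_1,\dots,x_n]$ whose minimal primes have height at most $c$.
\end{lemma}

\begin{proof}
Let $V_i$ be an irreducible component of $V$, of codimension $c_i$, with its reduced structure. Choose linear coordinates on $\bA^n=\bA^{n-c_i}\times\bA^{c_i}$ such that $V_i$ is finite over the first factor. The morphism
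\[
\pi_i:V_i\times\bA^{c_i}\to\bA^n,\qquad (v,u)\mapsto v+(0,u),
\]
is isomorphic to a base change of $V_i\to\bA^{n-c_i}$. So it is finite and surjective, and its source is integral. Let $u_1,\dots,u_{c_i}$ be the coordinates of $u$, and put $u_j=0$ for $c_i<j\le c$. The common zero set of the $u_j$ maps onto $V_i$.

Let $\pi$ be the disjoint union of the $\pi_i$. For a linear combination $\ell$, apply Lemma \ref{norm} to each $\pi_i$ and multiply the resulting equations.
\end{proof}

\begin{proposition}\label{induct}
Assume $(*)$, and let $s\ge0$. Let $Z\subseteq V$ be a closed set of dimension at most $s$ such that $U\to X\setminus Z$ is an affine morphism. Then $\ara(I)\le2c-1+s$.
\end{proposition}

\begin{proof}
The hypotheses are inherited by quotients and localizations of $R$. We use induction on $s$, for all rings at once.

Let $s=0$. Then $\pi^{-1}(Z)$ is a finite set, possibly empty. Since $k$ is infinite, after an invertible $k$-linear change of the $u_j$ we may assume that $u_1$ is nonzero at each point of $\pi^{-1}(Z)$ where some $u_j$ is nonzero. This is condition \eqref{cond} with $e=1$. So $W_1$ is avoided by $2c-2$ elements of $I$. By $(*)$ we have $\pi(V(u_1))=V(\nu)\supseteq V$, and we may take $\nu\in I$. Adding $\nu$ to the list gives $\ara(I)\le2c-1$.

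Let $s\ge1$ and $r=2c-2+s$. If a prime $\fp$ is not maximal, then $Z\cap\Spec R_\fp$ has dimension at most $s-1$. By induction $\ara(IR_\fp)\le r$, so $\Lambda_r\not\subseteq\fp$. By prime avoidance there is $\theta\in\Lambda_r$ that vanishes identically on no irreducible component of $Z$ of positive dimension. Then $Z\cap V(\theta)$ has dimension at most $s-1$.

Applying the induction hypothesis to $R/(\theta)$, we find $f_1,\dots,f_r\in I$ such that $f_1,\dots,f_r,\theta$ avoid $U$. Algorithm \ref{alg2} gives $\ara(I)\le r+1$.
\end{proof}

\begin{theorem}\label{codim}
Let $k$ be an infinite field, $c\ge1$ and $s\ge0$. Let $I\subset k[x_1,\dots,x_n]$ be a proper ideal whose minimal primes have height at most $c$. Assume that $I$ is locally generated by $c$ elements outside a closed set $Z\subseteq V$ of dimension at most $s$. Then
\[
\ara(I)\le3c-2+s .
\]
\end{theorem}

\begin{proof}
We will find $F_1,\dots,F_{c-1}\in I$ such that $U\cap V(F)\to V(F)\setminus Z$ is an affine morphism. The theorem then follows from Lemma \ref{noether} and Proposition \ref{induct}, applied to the quotient by $(F_1,\dots,F_{c-1})$.

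Let $g=(g_1,\dots,g_m)$ generate $I$, and let $P=\operatorname{Proj}\operatorname{Sym}(I)\subseteq X\times\bP^{m-1}$. Over $U$, the scheme $P$ is the graph of $x\mapsto[g(x)]$. Over $V\setminus Z$ its fibers have dimension at most $c-1$. We choose forms $H_1,\dots,H_{c-1}$ of degree $n$ in $m$ variables over $k$ such that the fibers of
\[
P_j=P\cap V(H_1,\dots,H_j)
\]
over $V\setminus Z$ have dimension at most $c-1-j$.

This is a standard count, compare \cite[\S3]{BD}. Let $j<c-1$, and let $E$ be the space of forms of degree $n$. The pairs $(x,H)$ for which the fiber of $P_j\cap V(H)$ over $x$ has dimension at least $c-1-j$ form a closed subset $\Sigma$ of $(V\setminus Z)\times E$. For a geometric point $x$, such a form $H$ vanishes on one of the finitely many positive-dimensional components of the fiber of $P_j$. This imposes at least $n+1$ linear conditions, since $n+1$ distinct points impose independent conditions on forms of degree $n$. Therefore $\dim\Sigma<\dim E$. As $k$ is infinite, we can take $H_{j+1}$ outside the image of $\Sigma$.

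Put $F_j=H_j(g)$, and let $x\in V\setminus Z$. The fiber of $P_{c-1}$ over $x$ is finite, so some linear form $H$ over $k$ has no zero on it. Since $P\to X$ is proper, $H$ has no zero on $P_{c-1}$ over an open neighborhood $N$ of $x$. As $H(g)\in I$, it follows that
\[
U\cap V(F)\cap N=D(H(g))\cap V(F)\cap N .
\]
So the morphism in question is affine near $x$. Over $U\cap V(F)$ it is an isomorphism.
\end{proof}

\begin{example}
For the $2$-minors of a generic $2\times(c+1)$ matrix we may take $s=0$, and the arithmetic rank is $2c-1$ by \cite{BS}. So the coefficient of $c$ in Theorem \ref{codim} cannot be lowered below $2$.
\end{example}

\begin{example}
The dependence on $s$ disappears for equisingular sets. Let $V\subset\bC^n$ be an algebraic set. Assume that each germ of the pair $(\bC^n,V)$ is analytically isomorphic to a germ of $(\bC^a,V')\times\bC^{n-a}$, where $V'$ is an algebraic set of pure codimension $c$ with finitely many singular points. By Theorem \ref{codim}, $V$ is locally the zero set of $3c-2$ holomorphic functions. By Corollary \ref{formal}, it is the zero set of $6c-3$ polynomials.
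\end{example}

\section{Conclusion and possible developments}

Up to a factor of two and a small additive constant, the arithmetic rank has the same invariance properties as the vanishing of local cohomology. It can be estimated on a finite cover, on each irreducible component, or in the completed local rings. The equations we construct are in general not homogeneous, even when the ideal is.

The bound $2c$ of Theorem \ref{main} is optimal for $c=1$. We have not determined the optimal bound for $c\ge2$, and we know of no example with $\ara(I)>\ara(IS)+1$. The factor of two arises because each step of Proposition \ref{flag} spends two equations. It would be interesting to know whether one of the two can be shared among all the steps.

\end{document}
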